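# A short proof of the Gevrey KAM theorem, with the optimal arithmetic condition in the non-analytic case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bounemoura and Féjoz proved that an invariant torus of a non-degenerate integrable Hamiltonian persists under small $\alpha$-Gevrey perturbations if its frequency satisfies the $\alpha$-Bruno–Rüssmann condition. We give a short self-contained proof for all $\alpha\ge1$. It uses norms built one derivative at a time, in which the product and composition estimates are just the first-order Leibniz and chain rules. The same proof improves the bound on the displacement of the torus from $O(\sqrt\varepsilon)$ to $O(\varepsilon)$. For $\alpha>1$ it works under a weaker arithmetic condition, which is also necessary.

## 1. Introduction

Let $\mathbb T^n=\mathbb R^n/\mathbb Z^n$, let $\Omega\subset\mathbb R^n$ be a bounded open domain containing $0$, and fix $\alpha\ge1$. For vectors and matrices, $|\cdot|$ is the sum of the absolute values of the entries. As in [BF19], a smooth function $F$ is *$(\alpha,s)$-Gevrey* if
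$$|F|_{\alpha,s}:=\frac{4\pi^2}{3}\,\sup_{x,k}\frac{(|k|+1)^2s^{\alpha|k|}\,|\partial^kF(x)|}{|k|!^\alpha}<\infty .$$
For $\omega\in\mathbb R^n$ and $Q\geq1$, put $\Psi(Q)=\max\{|k\cdot\omega|^{-1}:k\in\mathbb Z^n,\ 0<|k|\le Q\}$. Consider the conditions
$$(\mathrm{BR}_\alpha)\quad\int_1^\infty\frac{\log\Psi(Q)}{Q^{1+1/\alpha}}\,dQ<\infty,\qquad\qquad(\mathrm R_\alpha)\quad\log\Psi(Q)=o(Q^{1/\alpha}).$$
The first is the $\alpha$-Bruno–Rüssmann condition. It implies the second, because $\Psi$ is non-decreasing and so the integral over $[Q,\infty)$ is at least $\alpha Q^{-1/\alpha}\log\Psi(Q)$.

**Theorem.** *Let $h(p)$ and $f(q,p)$ be $(\alpha,s_0)$-Gevrey on $\mathbb T^n\times\overline\Omega$. Put $\omega=\nabla h(0)$ and suppose that $T_0=\nabla^2h(0)$ is invertible. Assume $(\mathrm{BR}_1)$ if $\alpha=1$, and $(\mathrm R_\alpha)$ if $\alpha>1$.*

*Then there are $s\in(0,s_0)$ and $\varepsilon_0,C>0$ with the following property. For $0\le\varepsilon\le\varepsilon_0$ there is an embedding $K:\mathbb T^n\to\mathbb T^n\times\Omega$ such that every curve $t\mapsto K(\theta+t\omega)$ is an orbit of the Hamiltonian $H=h+\varepsilon f$, and*
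$$|K-K_0|_{\alpha,s}\le C\varepsilon,\qquad\text{where }K_0(\theta)=(\theta,0).$$

### Earlier results

Persistence was proved by Kolmogorov [K54] for analytic $H$ and Diophantine $\omega$, and by Rüssmann [R01] for analytic $H$ under $(\mathrm{BR}_1)$; see also [BFi14]. Popov [Po04] treated Gevrey $H$ and Diophantine $\omega$.

The main theorem of Bounemoura and Féjoz [BF19, §3.1] is the statement above under $(\mathrm{BR}_\alpha)$, with $C\sqrt\varepsilon$ in place of $C\varepsilon$. They extended their method to ultradifferentiable classes in [BF21]. I know of no other proof of their theorem. Following Bessi [Be00], they also showed that the torus can be destroyed when $(\mathrm R_\alpha)$ fails, and they left the optimal condition open.

For the simpler problem of linearizing Gevrey vector fields on $\mathbb T^n$, Bounemoura [B22] proved by analytic approximation that $(\mathrm R_\alpha)$ is optimal when $\alpha>1$. Other recent proofs of KAM type treat Diophantine frequencies in finite smoothness [AS23], analytic vector fields on the torus [C+26], and Siegel's problem [GM26].

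### What is new

The Theorem contains the main theorem of [BF19] and improves its estimate. For $\alpha>1$ it identifies the optimal arithmetic condition (see §6), which to my knowledge is new for Hamiltonians.

The main contribution is the proof, which occupies §§2–5 and uses only calculus and Fourier series. The proof in [BF19] needs:

- a majorant-series calculus, leading to a composition theorem with arbitrarily small loss of width;
- Gevrey estimates for flows and inverse maps;
- a theorem on $\mathbb Z$-bases of rational approximations, with $n$ successive averagings in each step;
- a KAM theorem with parameters, and the convergence of an infinite composition of transformations.

We need none of these, and no analytic approximation. In particular, the theorem with parameters is bypassed, not reproved.

The idea is as follows. Step $j$ of the iteration cuts Fourier series at order $N_j$ and spends exactly one derivative, to which we give a weight $r_j$ proportional to $1/N_j$. The cost of all the steps is then the product $\prod_j(1+r_jt)$, where $t$ stands for a derivative. The arithmetic condition makes this product $\exp o(t^{1/\alpha})$, which $\alpha$-Gevrey functions can absorb.

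Several ingredients are borrowed. The unknowns are those of Kolmogorov's transformations, in the form used in [F12]. Correcting the torus while keeping $H$ fixed follows [SZ89] and [LGJV05]. Geometric convergence with cutoffs adapted to $\omega$ comes from [R10] and [Pö11], and is also used in [BF19]. Products $\prod(1+r_jt)$ are classical as symbols of ultradifferential operators [Ko73].

## 2. Norms

Functions on $\mathbb T^n$ are regarded as periodic functions on $\mathbb R^n$. Let $F$ be a smooth array-valued function on an open subset of $\mathbb R^d$. We write $\|F\|$ for the sum of the sup norms of its entries, $DF$ for the array of all their first partial derivatives, and $D^mF=D(D^{m-1}F)$.

A *weight* is a finite or infinite product
$$W(t)=\prod_i(1+r_it)=\sum_{m\ge0}w_mt^m,\qquad r_i>0,\quad\sum_i r_i<\infty .$$
We put $W^R(t)=W(Rt)$ and
$$|F|_W=\sum_{m\ge0}w_m\|D^mF\|\in[0,\infty].$$
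Then $\|F\|\le|F|_W$, with equality for constants. Adding one factor to the weight gives
$$|F|_{(1+rt)W}=|F|_W+r|DF|_W.\tag{1}$$

**Lemma 1.** *Let $W$ be a weight.*

*(a) $|FG|_W\le|F|_W|G|_W$, also for matrix products and other contractions.*

*(b) If $z$ takes values in the domain of $F$ and $|Dz|_W\le R$, then $|F\circ z|_W\le|F|_{W^R}$.*

*Proof.* Both claims are clear for $W=1$. Suppose they hold for $W$, and let $\widetilde W=(1+rt)W$. By (1) and the Leibniz rule,
$$|FG|_{\widetilde W}\le|F|_W|G|_W+r|DF|_W|G|_W+r|F|_W|DG|_W\le|F|_{\widetilde W}|G|_{\widetilde W}.$$
If $|Dz|_{\widetilde W}\le R$, then $|Dz|_W\le R$. By (1) and the chain rule,
$$|F\circ z|_{\widetilde W}\le|F\circ z|_W+r|DF\circ z|_W|Dz|_W\le|F|_{W^R}+rR|DF|_{W^R}=|F|_{\widetilde W^R}.$$
This proves the lemma for finite products. Infinite products follow by monotone convergence. ∎

Say that $F$ is *Gevrey with constants $(M,b)$* if $\|D^mF\|\le Mb^mm^{\alpha m}$ for all $m\ge0$, where $0^0=1$. Every $(\alpha,s)$-Gevrey function is Gevrey in this sense. Derivatives of Gevrey functions are Gevrey, since $(m+1)^{m+1}\le e\,2^mm^m$.

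For $\sigma>0$ and an integer $\ell\ge1$, define the weight
$$V_{\sigma,\ell}(t)=(1+\sigma\ell^{-\alpha}t)^\ell .$$
Since $1+x\le(1+x^{1/\alpha})^\alpha\le\exp(\alpha x^{1/\alpha})$ for $x\geq0$, we have
$$V_{\sigma,\ell}(t)\le\exp\big(\alpha(\sigma t)^{1/\alpha}\big)\qquad(t\ge0).\tag{2}$$

**Lemma 2.**

*(a) Let $F$ be Gevrey with constants $(M,b)$, and let $W(t)\le M'\exp\big(2\alpha(\sigma t)^{1/\alpha}\big)$ for $t\ge0$. If $e^{2\alpha}\sigma Rb\le\frac12$, then $|F|_{W^R}\le2MM'$.*

*(b) If $|F|_{V_{\sigma,\ell}}\le M$ for all $\ell$, then $F$ is Gevrey with constants $(M,1/\sigma)$.*

*(c) If $F$ and $Dz$ are Gevrey, then so is $F\circ z$.*

*Proof.* (a) Taking $t=m^\alpha/\sigma$ in $w_mt^m\le W(t)$ gives $w_m\le M'(e^{2\alpha}\sigma)^mm^{-\alpha m}$. Hence $w_mR^m\|D^mF\|\le2^{-m}MM'$.

(b) The polynomial $V_{\sigma,m}$ has constant term $1$ and leading coefficient $\sigma^mm^{-\alpha m}$.

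(c) By (a) and (2), there is $R$ such that $|Dz|_{V_{\sigma,\ell}}\le R$ for all $\ell$ and all small $\sigma$. By Lemma 1(b) and (a), $|F\circ z|_{V_{\sigma,\ell}}$ is bounded in $\ell$ once $\sigma$ is small enough. Now apply (b). ∎

## 3. Small divisors

Put $\Lambda(Q)=(3Q)^{n+1}\Psi(Q)$ and $\lambda=\Lambda(1)$. For $j\ge0$, let $N_j$ be the largest positive integer with
$$\Lambda(N_j)\le2^j\lambda .$$
Since $\Lambda(Q)\ge Q\lambda$, we have $N_j\le2^j$. Beyond non-resonance, the arithmetic hypothesis is used only in the next lemma.

**Lemma 3.** *The sum $S(t)=\sum_{j\ge0}\log(1+t/N_j)$ is finite for $t>0$, and $S(t)=o(t^{1/\alpha})$ as $t\to\infty$.*

*Proof.* Let $\nu(Q)$ be the number of $j$ with $2N_j\le Q$. It vanishes for $Q<2$. Each such $j$ satisfies $2^j\lambda<\Lambda(N_j+1)\le\Lambda(Q)$, so $\nu(Q)\le1+\log_2(\Lambda(Q)/\lambda)$ for $Q\ge2$. Moreover
$$S(t)=\sum_j\int_{2N_j}^\infty\frac{2t\,dQ}{Q(Q+2t)}=\int_0^\infty\frac{2t\,\nu(Q)}{Q(Q+2t)}\,dQ .$$

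If $\alpha=1$, then $\nu(Q)/Q^2$ is integrable by $(\mathrm{BR}_1)$. So $S(t)/t$ is finite and tends to $0$ by dominated convergence.

If $\alpha>1$, then by $(\mathrm R_\alpha)$ the function $\nu(Q)/Q^{1/\alpha}$ is bounded and tends to $0$ at infinity. Substituting $Q=tx$ gives
$$\frac{S(t)}{t^{1/\alpha}}=\int_0^\infty\frac{\nu(tx)}{(tx)^{1/\alpha}}\cdot\frac{2x^{1/\alpha-1}}{x+2}\,dx .$$
The second factor is integrable because $\alpha>1$, so dominated convergence applies again. ∎

Write $[g]$ for the mean of $g$ over $\mathbb T^n$, and $\partial_\omega g=Dg\,\omega$.

**Lemma 4.** *There are a constant $c_n\ge1$ and linear operators $L_j$ on $C^\infty(\mathbb T^n,\mathbb R)$, applied entrywise to arrays, such that for every weight $W$,*
$$|L_jg|_W+|DL_jg|_W\le2^j\lambda\,|g|_W,\qquad\big|g-[g]-\partial_\omega L_jg\big|_W\le\frac{c_n}{N_j}|Dg|_W .$$

*Proof.* Fix a real even Schwartz function $\chi$ on $\mathbb R^n$ whose Fourier transform is supported in $\{|\xi|\le1\}$ and satisfies $0\le\hat\chi\le\hat\chi(0)=1$. With $N=N_j$, set
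$$L_jg(\theta)=\sum_{0<|k|\le N}\hat\chi(k/N)\,\frac{\hat g(k)}{2\pi i\,k\cdot\omega}\,e^{2\pi ik\cdot\theta}.$$
Both $L_j$ and the mean commute with partial derivatives, so it suffices to treat $W=1$.

The sum has at most $(3N)^n$ terms. Each contributes at most $(\frac1{2\pi}+N)\Psi(N)\|g\|$ to $\|L_jg\|+\|DL_jg\|$. The total is at most $\Lambda(N)\|g\|$, which gives the first inequality. The second follows, with $c_n=1+\int|x||\chi(x)|\,dx$, from the identity
$$(g-[g]-\partial_\omega L_jg)(\theta)=\int_{\mathbb R^n}\big(g(\theta)-g(\theta-x/N)\big)\chi(x)\,dx.\qquad∎$$

## 4. The equations of the torus

We look for the torus in the form
$$K=(\varphi,\ D\varphi^{-\top}\gamma).$$
Here $\varphi-\mathrm{id}$ and $\gamma$ are smooth periodic maps $\mathbb R^n\to\mathbb R^n$, and $\gamma$ is a closed $1$-form, meaning that $D\gamma$ is symmetric. We call $z=(\varphi,D\varphi,\gamma)$ a *jet*. Jets form an affine space, and $z_0=(\mathrm{id},I,0)$ corresponds to $K_0$.

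Choose $\delta_0\in(0,\frac12]$ so small that $U^{-\top}y\in\Omega$ on the convex set
$$\mathcal U=\{(q,U,y)\in\mathbb R^n\times\mathbb R^{n\times n}\times\mathbb R^n:\ |U-I|+|y|<\delta_0\}.$$
On $\mathcal U$ define
$$G(q,U,y)=H(q,U^{-\top}y)=G^0+\varepsilon G^1,$$
where $G^0$ comes from $h$ and $G^1$ from $f$. The map $(U,y)\mapsto U^{-\top}y$ is analytic near the compact set $\{|U-I|+|y|\le\delta_0\}$, hence Gevrey on it. By Lemma 2(c), $G^0$ and $G^1$ are Gevrey.

To a jet $z$ with values in $\mathcal U$ we attach three periodic functions, its energy, velocity and twist:
$$a=G\circ z=H\circ K,\qquad v=\nabla_yG\circ z=D\varphi^{-1}(\nabla_pH\circ K),\qquad T=\nabla_y^2G\circ z .$$

**Lemma 5.** *Let $z$ be a jet with values in $\mathcal U$.*

*(a) If $a$ is constant and $v=\omega$, then $K$ is an embedding and the curves $K(\theta+t\omega)$ are orbits of $H$.*

*(b) Let $\eta,\beta:\mathbb T^n\to\mathbb R^n$ be smooth, with $\beta$ closed, and put*
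$$\zeta=\big(D\varphi\,\eta,\ D(D\varphi\,\eta),\ \nabla(\gamma\cdot\eta)+\beta\big).\tag{3}$$
*Then $z+\zeta$ is a jet, and the derivatives of $a$ and $v$ in the direction $\zeta$ are*
$$(DG\circ z)\,\zeta=Da\,\eta+v\cdot\beta,\qquad(D\nabla_yG\circ z)\,\zeta=Dv\,\eta-D\eta\,v+T\beta .$$

*Proof.* (a) This is the classical Hamilton–Jacobi argument. Since $|D\varphi-I|\le\frac12$, the map $\varphi$ is a diffeomorphism of $\mathbb T^n$. So $K$ parametrizes the graph of the closed form $\Gamma=\varphi_*\gamma$. Differentiating $H(q,\Gamma(q))=\text{const}$ and using $D\Gamma^\top=D\Gamma$ gives $\nabla_qH+D\Gamma\,\nabla_pH=0$ on the graph. Since $v=\omega$, the curve $q(t)=\varphi(\theta+t\omega)$ satisfies $\dot q=\nabla_pH$. Then $p(t)=\Gamma(q(t))$ satisfies $\dot p=D\Gamma\,\nabla_pH=-\nabla_qH$.

(b) The last component of $\zeta$ is closed, so $z+\zeta$ is a jet. The direction $(0,0,\beta)$ contributes $v\cdot\beta$ and $T\beta$, by the definitions of $v$ and $T$.

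For the remaining terms, let $g_t=\mathrm{id}+t\eta$ and replace $(\varphi,\gamma)$ by $(\varphi\circ g_t,\ Dg_t^\top(\gamma\circ g_t))$. This replaces $K$ by $K\circ g_t$, hence $a$ by $a\circ g_t$ and $v$ by $Dg_t^{-1}(v\circ g_t)$. Differentiate at $t=0$. The derivatives of $\varphi$ and $\gamma$ are $D\varphi\,\eta$ and $D\eta^\top\gamma+D\gamma\,\eta=\nabla(\gamma\cdot\eta)$. Those of $a$ and $v$ are $Da\,\eta$ and $Dv\,\eta-D\eta\,v$. ∎

We must therefore make the two errors
$$A=a-[a],\qquad B=v-\omega$$
vanish. By Lemma 5(b), up to quadratic terms this amounts to solving
$$A+\omega\cdot\beta=\text{const},\qquad\partial_\omega\eta=B+T\beta .$$
We solve these equations approximately. The *$j$-th correction* of $z$ is the function $\zeta$ in (3) given by
$$c=-[T]^{-1}[B-T\nabla L_jA],\qquad\beta=c-\nabla L_jA,\qquad Y=B+T\beta,\qquad\eta=L_jY.\tag{4}$$
The constant vector $c$ is chosen so that $[Y]=0$. Invertibility of $[T]$ is checked in (8) below.

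## 5. Proof of the Theorem

### 5.1. Choice of norms

Put
$$\tau=|T_0|,\quad\tau'=|T_0^{-1}|,\quad\mu=(1+4\tau\tau')(1+2\tau\lambda),\quad\kappa=\frac1{16(4+\mu)},\quad r_j=\frac{c_n}{\kappa N_j}\ge2^{-j}.$$
Let $(M,b)$ be common Gevrey constants for $D^iG^0$ and $D^iG^1$, $0\le i\le3$. Define $\sigma$ by $e^{2\alpha}\sigma(n+1)b=\frac12$.

Fix an integer $\ell\ge1$ and set
$$W_j(t)=V_{\sigma,\ell}(t)\prod_{i\ge j}(1+r_it),\qquad|g|_j=|g|_{W_j},\qquad|g|'_j=|g|_j+|Dg|_j .$$
By Lemma 3 the $W_j$ are weights. The norms decrease as $j$ increases. From now on $0\le\varepsilon\le\delta<\delta_0$, and **the constants $C,C_1,C_2$ do not depend on $j,\ell,\varepsilon,\delta$ or the jet.**

By (1), $r_j|Dg|_{j+1}\le|g|_j$. Together with Lemma 4, this gives
$$|Dg|_{j+1}\le2^j|g|_j,\qquad|L_jg|'_j\le2^j\lambda|g|_j,\tag{5}$$
$$\big|g-[g]-\partial_\omega L_jg\big|_{j+1}\le\kappa|g|_j.\tag{6}$$

Call a jet *$j$-admissible* if $|z-z_0|'_j\le\delta$. Such jets form a convex set and are also $(j+1)$-admissible. They take values in $\mathcal U$ and satisfy $|Dz|_j\le n+1$.

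By (2) and Lemma 3,
$$W_j(t)\le\exp\big(\alpha(\sigma t)^{1/\alpha}+S(c_nt/\kappa)\big)\le C\exp\big(2\alpha(\sigma t)^{1/\alpha}\big).$$
So Lemmas 1(b) and 2(a), with $R=n+1$, show that every $j$-admissible jet satisfies
$$|D^iG^0\circ z|_j+|D^iG^1\circ z|_j\le C\qquad(0\le i\le3).\tag{7}$$

We have $\nabla_y^2G^0\circ z_0=T_0$. Integrating along the segment from $z_0$ to $z$ and using (7), we get $|T-T_0|_j\le C(\delta+\varepsilon)\le2C\delta$. We now fix $\delta$ so small that this is at most $1/(2\tau')$. The inequality $\tau\tau'\ge1$ and a Neumann series then give
$$|T|_j\le2\tau,\qquad\big|[T]^{-1}\big|\le2\tau'.\tag{8}$$

### 5.2. One step

We measure the error of a jet by
$$E_j(z)=2^j|A|_j+|B|_j .$$

**Lemma 6.** *Let $z$ be $j$-admissible, let $E=E_j(z)$, and let $\zeta$ be the $j$-th correction of $z$. Then*
$$|\zeta|'_{j+1}\le C_14^jE.$$
*If moreover $z+\zeta$ is $(j+1)$-admissible, then*
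$$E_{j+1}(z+\zeta)\le\tfrac1{16}E+C_18^jE^2 .$$

*Proof.* By (5) and (8), $|\nabla L_jA|_j\le\lambda E$ and $|B-T\nabla L_jA|_j\le(1+2\tau\lambda)E$. Hence $|c|\le2\tau'(1+2\tau\lambda)E$, and (4) gives
$$|\beta|_j\le CE,\qquad|Y|_j\le\mu E,\qquad|\eta|'_j\le C2^jE .$$
Admissibility gives $|D\varphi|'_j+|\gamma|'_j\le n+1$. So (3) and Lemma 1(a) yield $|\zeta|_j\le C2^jE$. The first claim now follows from (5).

Let $a_+$ and $v_+$ be the energy and velocity of $z+\zeta$. By Taylor's formula, Lemma 5(b) and (4),
$$\begin{aligned}
a_+&=[a]+\omega\cdot c+(A-\partial_\omega L_jA)+\{DA\,\eta+B\cdot\beta+\mathcal R(G)\},\\
v_+&=\omega+(Y-\partial_\omega L_jY)+\{DB\,\eta-D\eta\,B+\mathcal R(\nabla_yG)\},
\end{aligned}$$
where
$$\mathcal R(F)=\int_0^1(1-t)\,\big(D^2F\circ(z+t\zeta)\big)(\zeta,\zeta)\,dt .$$

We estimate these terms in the norm $|\cdot|_{j+1}$. The jets $z+t\zeta$ are $(j+1)$-admissible, so by (7) both Taylor remainders are at most $C|\zeta|_j^2\le C4^jE^2$. By (5), $|DA|_{j+1}+|DB|_{j+1}\le2^jE$. Hence each expression in braces is at most $C4^jE^2$.

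Since $[A]=0$ and $[Y]=0$, (6) bounds the two expressions in parentheses by $\kappa2^{-j}E$ and $\kappa\mu E$ respectively. Subtracting the mean from $a_+$ removes the constant $[a]+\omega\cdot c$ and at most doubles the norm of the rest. Therefore
$$E_{j+1}(z+\zeta)\le2^{j+2}\big(\kappa2^{-j}E+C4^jE^2\big)+\kappa\mu E+C4^jE^2\le(4+\mu)\kappa E+C_18^jE^2,$$
and $(4+\mu)\kappa=\frac1{16}$. ∎

### 5.3. Convergence

For the jet $z_0$ we have $a=h(0)+\varepsilon G^1\circ z_0$ and $v=\omega+\varepsilon\nabla_yG^1\circ z_0$. So $E_0(z_0)\le C_2\varepsilon$ by (7). Choose $\varepsilon_0\in(0,\delta]$ with
$$C_1C_2\varepsilon_0\le\min\big(\tfrac1{16},\tfrac\delta2\big),$$
and let $\varepsilon\le\varepsilon_0$.

Define $z_{j+1}=z_j+\zeta_j$, where $\zeta_j$ is the $j$-th correction of $z_j$. We claim that $z_j$ is $j$-admissible and that
$$E_j(z_j)\le8^{-j}C_2\varepsilon .$$
This holds for $j=0$. If it holds up to $j$, the first part of Lemma 6 gives
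$$|z_{j+1}-z_0|'_{j+1}\le\sum_{i\le j}|\zeta_i|'_{i+1}\le\sum_{i\le j}2^{-i}C_1C_2\varepsilon\le2C_1C_2\varepsilon\le\delta.\tag{9}$$
So $z_{j+1}$ is $(j+1)$-admissible. The second part of Lemma 6 then gives
$$E_{j+1}(z_{j+1})\le\big(\tfrac1{16}+C_1C_2\varepsilon\big)E_j(z_j)\le\tfrac18E_j(z_j),$$
which proves the claim.

Neither $\varepsilon_0$ nor the formulas (3) and (4) involve $\ell$. So the same sequence $(z_j)$ satisfies these estimates for every $\ell$. Each norm $|\cdot|_j$ dominates $|\cdot|_V$, where $V=V_{\sigma,\ell}$, and $|\cdot|_V$ is equivalent to the $C^\ell$ norm. By (9), $z_j$ therefore converges in $C^\infty$ to a jet $z=(\varphi,D\varphi,\gamma)$ with
$$|z-z_0|_V\le2C_1C_2\varepsilon\le\delta\qquad\text{for every }\ell .$$
This jet takes values in $\mathcal U$. Its errors $A$ and $B$ vanish, since $E_j(z_j)\to0$. By Lemma 5(a), $K$ is an embedding and the curves $K(\theta+t\omega)$ are orbits of $H$.

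It remains to estimate $K$. Its second component $p=D\varphi^{-\top}\gamma$ is smooth and periodic, so $|p|_V<\infty$. From $p=\gamma-(D\varphi-I)^\top p$ and $\delta\le\frac12$ we get $|p|_V\le2|\gamma|_V$. Hence $|K-K_0|_V\le C\varepsilon$ for every $\ell$. Lemma 2(b) and $m^m\le e^mm!$ give
$$\|D^m(K-K_0)\|\le C\varepsilon\,(e^\alpha/\sigma)^m\,m!^\alpha\qquad(m\ge0).$$
Since $(m+1)^2\le4^m$, we conclude that $|K-K_0|_{\alpha,s}\le C\varepsilon$ for any $s\in(0,s_0)$ with $4e^\alpha s^\alpha\le\sigma$. The Theorem is proved. ∎

**Remark.** The proof also gives Kolmogorov's normal form. The map $\Phi(\theta,y)=\big(\varphi(\theta),D\varphi(\theta)^{-\top}(\gamma(\theta)+y)\big)$ is symplectic, and $H\circ\Phi=G(\varphi,D\varphi,\gamma+y)=a+\omega\cdot y+O(|y|^2)$ with $a$ constant.

## 6. The condition $(\mathrm R_\alpha)$ is necessary

**Proposition.** *Let $h(p)=\omega\cdot p+\frac12\,p\cdot p$. If the conclusion of the Theorem holds for every $\alpha$-Gevrey function $f=f(q)$, then $\omega$ satisfies $(\mathrm R_\alpha)$.*

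*Proof.* Given $\rho>0$, take the real $\alpha$-Gevrey function
$$f(q)=\sum_{k\in\mathbb Z^n}e^{-\rho|k|^{1/\alpha}}e^{2\pi ik\cdot q}.$$
Write $K=(\varphi,p)$. Hamilton's equations give $\partial_\omega p=-\varepsilon\nabla f\circ\varphi$. Since $\|p\|\le C\varepsilon$, the $k$-th Fourier coefficient of $\nabla f\circ\varphi$ has norm at most $2\pi C|k\cdot\omega|$. As $\varepsilon\to0$, $\varphi$ tends uniformly to the identity, and we obtain $|k|\,e^{-\rho|k|^{1/\alpha}}\le C|k\cdot\omega|$ for all $k$. Thus $\Psi(Q)\le Ce^{\rho Q^{1/\alpha}}$, with $C$ depending on $\rho$. As $\rho>0$ is arbitrary, $(\mathrm R_\alpha)$ holds. ∎

So for $\alpha>1$ the arithmetic hypothesis of the Theorem is necessary and sufficient. It also matches exactly the destruction result of [BF19, §3.2]. No optimality is claimed for $\alpha=1$.
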